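\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\scri{\mathscr I}
\def\p{\partial}
\def\eps{\epsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\bg{\bar g}
\def\bM{\overline M}
\def\td{\widetilde\partial}
\def\tP{\widetilde P}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Determination of vacuum space-times from infinity]{Determination of vacuum space-times from measurements at anti-de Sitter infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

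\begin{abstract}
We study the inverse boundary value problem for the vacuum Einstein equations with negative cosmological constant in dimension at least four. One perturbs the metric on an open part $V$ of conformal infinity and records the response of the boundary stress-energy tensor on $V$. We prove that the third order response determines the space-time up to isometry in the causal wedge of $V$. No matter fields or interior sources are used, and no stationarity, analyticity, convexity or smallness is assumed. In particular, for the usual static boundary, measurements near one world line at infinity determine the whole exterior of a dynamical black hole.
\end{abstract}
\maketitle

%==================================%
\section{Introduction}
Kurylev, Lassas and Uhlmann \cite{KLU} showed that the nonlinear interaction of waves can reveal a space-time far from the place where the waves are produced and observed. For the Einstein equations this was carried out with scalar fields in \cite{KLOU}, with electromagnetic sources by Lassas, Uhlmann and Wang \cite{LUW}, whose paper is our starting point, and with more general sources in \cite{UW}. In these works the observer is inside the space-time and acts on it through matter fields, whose sources must be made compatible with the Bianchi identity. When the cosmological constant is negative, the vacuum equations can be driven with no matter at all. There is a time-like boundary at infinity, the metric on it is a free Dirichlet datum, and the Neumann datum is the boundary stress-energy tensor. Whether these data determine the interior is the Calder\'on problem for the Einstein equations. It is also the classical form of a basic question about the AdS/CFT correspondence \cite{Wi, HR, BFLRZ}: do the observables in a boundary region determine the geometry of its causal wedge? We answer this affirmatively for time-dependent vacuum space-times in every dimension $n+1\geq4$.

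We describe the model first, and then the data and the theorem.

\subsection{The Einstein equations with a conformal boundary}
Let $\bM$ be a connected manifold of dimension $n+1\geq 4$ with boundary $\scri$ and interior $M$. We fix a collar of $\scri$ with coordinates $(x,y)$, $x\geq0$, $y\in\scri$, and extend $x$ to a smooth function which is positive on $M$. Let $\A^s$ be the space of smooth tensor fields on $M$ whose components satisfy $(x\p_x)^j\p_y^\alpha u=O(x^s)$ for all $j,\alpha$, locally uniformly on $\bM$. We put $\A^{s-}=\bigcap_{s'<s}\A^{s'}$. The vacuum equations are
\begin{equation}\label{ein}
\Ric(g)+ng=0 .
\end{equation}

We use the following result of Fefferman and Graham \cite[Chap.\ 4]{FG}. Each Lorentzian metric $h$ on $\scri$ determines natural tensors $h_{(2j)}$, $0\leq 2j<n$, with $h_{(0)}=h$ and with $2j$ derivatives of $h$ in every term of $h_{(2j)}$, such that
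\begin{equation}\label{fg}
x^{-2}\big(dx^2+\mathcal H_x(h)\big),\qquad \mathcal H_x(h)=\sum_{0\leq 2j<n}x^{2j}h_{(2j)},
\end{equation}
solves \eqref{ein} with an error in $x^{n-2}C^\infty$. We call a solution $(M,g)$ of \eqref{ein} an \emph{asymptotically anti-de Sitter vacuum space-time} if $\bg=x^2g$ has the following properties.
\begin{enumerate}
\item[(A1)] In the collar, $\bg=dx^2+h_x$ and $h_x-\mathcal H_x(h)\in\A^{n-}$, where $h$ is a smooth Lorentzian metric on $\scri$.
\item[(A2)] There is a smooth function $t$ on $\bM$ whose gradient is time-like and is tangent to $\scri$, and which takes all real values on every inextendible causal curve of $(\bM,\bg)$.
\end{enumerate}
Condition (A1) holds when $h_x$ has the usual expansion
\[
h_x\sim\mathcal H_x(h)+x^n\log x\;h_{(*)}+x^nh_{(n)}+\cdots.
\]
Here $h_{(n)}$ is the first coefficient not determined by $h$. Up to a constant factor and local expressions in $h$, it is the boundary stress-energy tensor \cite{HSS}. Condition (A2) is global hyperbolicity in the presence of a time-like boundary, see \cite{AFS}. The future is the direction of increasing $t$. Neither $\scri$ nor the level sets of $t$ need be compact.

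\subsection{The inverse problem and the main results}
We change the boundary metric to $h+\eps_1f_1+\eps_2f_2+\eps_3f_3$, where the $f_j$ are smooth trace-free symmetric $2$-tensors on $\scri$ with compact, pairwise disjoint supports. Let $Kf=\frac{d}{d\eps}\mathcal H_x(h+\eps f)|_{\eps=0}$. A \emph{causal perturbation} with these data is an expression
\begin{equation}\label{pert}
g_\eps=x^{-2}\Big(\bg+\sum_{\emptyset\neq I\subset\{1,2,3\}}\eps^Ik_I\Big),\qquad \eps^I=\prod_{j\in I}\eps_j,
\end{equation}
which solves \eqref{ein} modulo $\eps_1^2,\eps_2^2,\eps_3^2$, equals $g$ for all sufficiently negative $t$, and satisfies
\begin{equation}\label{bc}
k_j-Kf_j\in\A^{n-}\ \text{ in the collar},\qquad k_I\in\A^{n-}\ \text{ for }|I|\geq2 .
\end{equation}
We show in Proposition \ref{resp} that causal perturbations exist, and that
\begin{equation}\label{data}
\La(f_1,f_2,f_3)=\lim_{x\to0}x^{-n}k_{123}^\circ\qquad\text{on }\scri\setminus\textstyle\bigcup_j\supp f_j
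\end{equation}
exists and does not depend on the choice of perturbation. Here $k^\circ$ is the trace-free part of the restriction of $k$ to the level sets of $x$. We call $\La$ the \emph{third order response}.

Suppose that a family of exact solutions has these boundary metrics, equals $g$ in the past, and depends smoothly on $\eps$ together with its expansion at $\scri$. Its Taylor polynomial is then a causal perturbation. So $\La$ is the third derivative of the Dirichlet-to-Neumann map $h\mapsto h_{(n)}$, with the trace removed. In physical terms it is the retarded four-point function of the stress-energy tensor at separated points. Existence theorems for exact solutions are given in \cite{Fr, EK}. We neither use nor prove such a theorem, because $\La$ is defined by linear equations.

Let $V\subset\scri$ be open. We write $p\ll_Vp'$ if there is a future-pointing time-like curve from $p$ to $p'$ in $V$. With $I^\pm$ denoting the chronological future and past in $\bM$, the \emph{causal wedge} of $V$ is
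\[
W(V)=\bigcup_{p\ll_Vp'}I^+(p)\cap I^-(p')\cap M .
\]

\begin{theorem}\label{main}
Let $(M^{(i)},g^{(i)})$, $i=1,2$, be asymptotically anti-de Sitter vacuum space-times of dimension $n+1\geq4$. Suppose that their boundaries contain a common open set $V$, on which the boundary metrics and the time orientations agree. Assume that
\[
\La^{(1)}(f_1,f_2,f_3)=\La^{(2)}(f_1,f_2,f_3)\qquad\text{on }V\setminus\textstyle\bigcup_j\supp f_j
\]
for all trace-free $f_1,f_2,f_3$ with compact, pairwise disjoint supports in $V$. Then there is a diffeomorphism $\Psi:W^{(1)}(V)\to W^{(2)}(V)$ with $\Psi^*g^{(2)}=g^{(1)}$, which extends continuously to the identity on $V$.
\end{theorem}

\begin{cor}\label{cor}
The response on $V$ determines the following regions up to isometry.
\begin{enumerate}
\item The region $I^+(V)\cap I^-(V)\cap M$, if $V$ is a chronological diamond of $(\scri,h)$, however small or large.
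\item The domain of outer communication $I^+(\scri)\cap I^-(\scri)\cap M$, if $(\scri,h)=(\R\times\Sigma,-ds^2+h_\Sigma)$ with $\Sigma$ connected, and $V=\R\times U$ for some non-empty open $U\subset\Sigma$.
\end{enumerate}
\end{cor}

Indeed, for $p,p'\in V$ in case (1), and for $p,p'\in\scri$ in case (2), there are $\tilde p\ll_V\tilde p'$ with $\tilde p\ll p$ and $p'\ll\tilde p'$. So the regions in question equal $W(V)$. They are exactly the regions that waves can reach from $V$ and from which they can return to $V$. The topology of the region is determined as well. Caustics, trapped light rays and horizons are allowed.

The proof has three ingredients. The first is a gauge in which the linearized equations have no singular coupling at $\scri$. For exact anti-de Sitter space this is the modified de Donder gauge of Metsaev \cite{Me}. We combine it with twisted derivatives, as in Warnick \cite{Wa}, and launch high frequency gravitational waves from infinity. The second is the interaction of three such waves, tested against a fourth. Three-wave interactions were used in \cite{CLOP}, and with oscillatory solutions in \cite{FO, FLO}. The third is a geometric test: the data tell whether a given light ray from $V$ meets a given causal diamond with vertices in $V$. This test replaces the layer stripping of \cite{KLU}. Together with the fact that infinity is at infinite affine distance, it lets us avoid following any wave through a reflection at $\scri$.

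We now compare with earlier work at conformal infinity. Holzegel and Shao \cite{HS} proved that a single pair $(h,h_{(n)})$ determines a vacuum metric near a boundary domain satisfying a null convexity condition. On the standard boundary, a time slab satisfies it exactly when its length exceeds $\pi$. We use more data, but need no such condition and reach the whole wedge. Enciso, Uhlmann and Wrochna \cite{EUW} recover the Taylor series of the metric at $\scri$ from the Dirichlet-to-Neumann map of the Klein--Gordon equation. Passing from there to the interior requires analyticity or unique continuation, as in the Riemannian result \cite{GS}. For semilinear scalar equations on manifolds with a finite null-convex boundary, see \cite{HUZ}.

In physics, Engelhardt and Horowitz \cite{EH, EH2} proposed to reconstruct the metric from the intersections of light cones with $\scri$, and to find these from the expected singularities of correlation functions \cite{MSZ}; see also \cite{CCN}. Theorem \ref{main} is a rigorous result in this direction for pure gravity. It includes the region inside the photon sphere, which the procedure in \cite{EH} does not reach. The use of the Einstein equations to fix a conformal factor goes back to \cite{KLU, EH2}.

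In Section \ref{secwell} we construct the response. Section \ref{secwave} produces waves from infinity, and Section \ref{secint} treats their interaction. Theorem \ref{main} is proved in Section \ref{secinv}. The interaction symbol is computed in Appendix \ref{secapp}.

%==================================%
\section{Well-posedness of the perturbed Einstein equations}\label{secwell}
\subsection{Notations}\label{secnot}
Unless stated otherwise, covariant derivatives, traces and the complex bilinear pairing $\langle\cdot,\cdot\rangle$ refer to $\bg$, and $\Box=\nabla^\mu\nabla_\mu$. We write
\[
N=\nabla x,\quad k_N=k(N,\cdot),\quad \widehat k=k-\tfrac12(\tr k)\bg,\quad \alpha\cdot\beta=\tfrac12(\alpha\otimes\beta+\beta\otimes\alpha),\quad \nu=\tfrac{n-1}2.
\]
A \emph{b-operator} is a polynomial in $x\p_x,\p_y$ with coefficients in $\A^0$. In the collar we use frames that are parallel along $N=\p_x$. They agree with $x$-independent frames modulo $\A^2$. We fix a cutoff $\chi(r)$ equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. The letter $\rho$ denotes a cutoff supported in the collar and equal to $1$ near $\scri$.

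By (A1), the double of $(\bM,\bg)$ across $\scri$ has a $C^2$ metric, and $\scri$ is totally geodesic. The folding map to $\bM$ preserves causal curves, so the double is globally hyperbolic by (A2). We take the relations $\leq,\ll$ and the sets $J^\pm,I^\pm$ from the double and restrict them to $\bM$. Standard causality theory holds for $C^2$ metrics \cite{Ch}. Thus $\leq$ is closed, $\ll$ is open, and $J^-(Z)\cap\{t\geq t_0\}$ is compact for compact $Z$, as is its time reverse. Moreover:
\begin{enumerate}
\item[(C)] If a causal curve in $\bM$ from $p$ to $q$ meets $M$, and $p\not\ll q$, then the curve is an unbroken null geodesic which meets $\scri$ at most at its ends.
\end{enumerate}

A \emph{ray} is a maximal future-directed null geodesic of $M$, together with its initial and final points on $\scri$ if it has them. It is transversal to $\scri$ at these points. Distinct rays are nowhere tangent in $M$. For $\theta=(p,\eta)$, with $\eta\in T_p\scri$ a future unit time-like vector, let $\gamma_\theta$ be the ray starting at $p$ in the direction $\eta+\p_x$. It depends smoothly on $\theta$, as one sees by using $x$ as the parameter near $p$. We say that a ray \emph{returns in} a set if it has a final point in that set. If $\gamma_\theta$ does not return in $J^-(p_0)$, then it contains a point of $M\setminus J^-(p_0)$, after which it never meets $J^-(p_0)$. Hence this condition is open in $(\theta,p_0)$.

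\subsection{The reduced equations}
Let $E(k)$ be the left side of \eqref{ein} for the metric $x^{-2}(\bg+k)$. Let $L_j$ be its $j$-th derivative at $k=0$, and $L=L_1$. The conformal transformation law of the Ricci tensor reads
\begin{equation}\label{conf}
E=\Ric+\frac{n-1}x\nabla^2x+\Big(\frac{\Box x}x+\frac{n(1-|dx|^2)}{x^2}\Big)(\bg+k),
\end{equation}
where the right side is computed with $\bg+k$. Each $x^2L_j$ is multilinear in the arguments and their derivatives by $x\p_x,x\p_y$, with coefficients in $\A^0$. Define
\[
Gk=\dv\widehat k-\frac{n-1}xk_N,\qquad D\xi=\sym\nabla\xi-\frac{\xi(N)}x\bg=\tfrac12x^2\mathcal L_{\xi^\sharp}g .
\]
Then $x^2G=\dv_g-\frac12d\tr_g$. The Bianchi identity and diffeomorphism invariance therefore give $GL=0$ and $LD=0$. Our gauge condition is $Gk=0$, and the reduced operators are
\begin{equation}\label{red}
P=2(DG-L),\qquad P'=2GD,\qquad\text{so that}\quad GP=P'G .
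\end{equation}

In the collar, put $\mathsf e=(n-2)dx^2-h_x$. Symmetric tensors split into tangential tensors, tensors $dx\cdot\alpha$ with $\alpha$ tangential, and multiples of $\mathsf e$. Let $S$ act on these three summands by $n$, $n-1$ and $n-2$. On one-forms, let $S$ act by $n$ on tangential forms and by $n-1$ on $dx$. Both splittings are parallel along $N$.

\begin{lemma}\label{form}
The operators $P$ and $P'$ have the form $\Box-\frac{n-1}x\nabla_N+U$, where $U$ is a smooth bundle map on $M$ and $U-x^{-2}S(n-S)\in\A^0$ in the collar.
\end{lemma}
\begin{proof}
In the collar $|dx|^2=1$, $\nabla^2x\in\A^1$, and the curvature of $\bg$ is in $\A^0$. Write $\equiv$ for equality modulo zeroth order terms with coefficients in $\A^0$. Linearizing \eqref{conf} gives
\begin{align*}
Lk&\equiv-\tfrac12\Box k+\sym\nabla\dv\widehat k-\frac{n-1}x\big(\sym\nabla k_N-\tfrac12\nabla_Nk\big)+\Big(\frac{nk_{NN}}{x^2}-\frac{(\dv\widehat k)(N)}x\Big)\bg\\
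&\equiv-\tfrac12\Box k+\frac{n-1}{2x}\nabla_Nk+DGk-\frac{(n-1)dx\cdot k_N-k_{NN}\bg}{x^2}.
\end{align*}
The map $k\mapsto2(n-1)dx\cdot k_N-2k_{NN}\bg$ acts on the three summands by $0$, $n-1$ and $2(n-2)$, so it equals $S(n-S)$. For $P'$ we subtract the identities
\begin{align*}
2\dv\widehat{D\xi}&\equiv\Box\xi+(n-1)d\big(x^{-1}\xi(N)\big),\\
\tfrac{2(n-1)}x(D\xi)_N&\equiv\tfrac{n-1}x\big(\nabla_N\xi+d(\xi(N))-2x^{-1}\xi(N)dx\big),
\end{align*}
and obtain $P'\xi\equiv\Box\xi-\frac{n-1}x\nabla_N\xi+\frac{n-1}{x^2}\xi(N)dx$.
\end{proof}

\subsection{The causal inverse}
Let $\mathsf P$ be $P$ or $P'$, and let $m=n-2$ or $n-1$ be the least eigenvalue of $S$. We impose the boundary condition
\[
u\in\A^{m-},\qquad (x\nabla_N-S)u\in\A^{m+2-}\ \text{ in the collar}.
\]
The resulting Fr\'echet space is $\D(\mathsf P)$. Integration in $x$ shows that, in the collar,
\begin{equation}\label{dom}
\begin{split}
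\D(P)&=\{x^{n-2}a\,\mathsf e+x^{n-1}dx\cdot\alpha\}+\A^{n-},\\
\D(P')&=\{x^{n-1}a\,dx+x^n\beta\}+\A^{n+1-},
\end{split}
\end{equation}
where $a$ is a smooth function and $\alpha,\beta$ are smooth one-forms on $\scri$. A subscript $+$ indicates sections that vanish for sufficiently negative $t$.

Put $\tP=x^{-\nu}\mathsf Px^\nu$, $\sigma=S-\nu$, $\sigma_0=m-\nu\geq0$ and $\td=\p_x-\sigma/x$. By Lemma \ref{form}, $\tP-\Box$ has order zero, and in the collar
\begin{equation}\label{twist}
\tP=(\p_x+\sigma/x)\td+h_x^{ab}\p_a\p_b+B,
\end{equation}
with $B$ a first order b-operator. The first term is $\p_x^2-\sigma(\sigma-1)x^{-2}$. For $v=x^{-\nu}u$, the boundary condition says that $v\in\A^{\sigma_0-}$ and $\td v\in\A^{\sigma_0+1-}$.

\begin{prop}\label{inverse}
The map $\mathsf P:\D(\mathsf P)_+\to\A^{m-}_+$ is bijective, and $\supp\mathsf P^{-1}F\subset J^+(\supp F)$. The inverse is continuous on sections supported in a fixed set $\{t\geq t_0\}$. Also, $\mathsf P$ is injective on $\A_+^{n-1-}$.
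\end{prop}
\begin{proof}
\textbf{Step 1: uniqueness and support.} Choose a Hermitian fibre metric and a compatible connection $\nabla^0$ which, near $\scri$, are independent of $x$ and split along the eigenspaces of $\sigma$. Let $\widetilde\nabla=\nabla^0-\rho\sigma\,dx/x$. Let $X$ be a future time-like vector field which is tangential and independent of $x$ near $\scri$. The energy current
\[
Y^\mu=\tfrac12X^\mu\big((\widetilde\nabla^\alpha v,\widetilde\nabla_\alpha v)+|v|^2\big)-\operatorname{Re}(\widetilde\nabla^\mu v,\widetilde\nabla_Xv)
\]
is future causal, and $Yt$ is comparable to $|\widetilde\nabla v|^2+|v|^2$. Near $\scri$ the operator $\widetilde\nabla_X$ commutes with $\td$, so
\[
\p_x\operatorname{Re}(\td v,\widetilde\nabla_Xv)=\operatorname{Re}\big((\p_x+\sigma/x)\td v,\widetilde\nabla_Xv\big)+\tfrac12X|\td v|^2 .
\]
Also $|Bv|\leq C(|\widetilde\nabla v|+|v|)$. Therefore $|\dv Y|\leq C\,Yt$ wherever $\tP v=0$, with $C$ locally bounded on $\bM$.

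Suppose $\tP v=0$ on $J^-(p)$, and integrate $\dv(e^{-\tau t}Y)$ over $J^-(p)\cap\{x>\delta\}$. The flux through the achronal Lipschitz boundary of $J^-(p)$ is non-negative. For $u\in\D(\mathsf P)$ we have $v\in\A^{0-}$ and $\td v\in\A^{1-}$. For $u\in\A^{n-1-}$ we have $v\in\A^{1-}$ and $\td v\in\A^{0-}$. In both cases the energy is finite and the flux through $x=\delta$ tends to zero. Taking $\tau$ large gives $v=0$ on $J^-(p)$.

\textbf{Step 2: local existence at $\scri$.} In a small chart, extend $h_x$ to $[0,\infty)\times\R^n$ keeping it close to a constant metric, and cut off $B$. Each eigenvalue of $2\sigma$ is a non-negative integer. Regard the corresponding components of $x^{-\sigma}v$ as radial functions of $z\in\R^{2\sigma+1}$, with $x=|z|$. Then $\tP-B$ becomes the wave operator $\Delta_z+h^{ab}_{|z|}\p_a\p_b$, and the energy above becomes the usual energy. The coefficients and all their $y$-derivatives are Lipschitz, and $B$ is bounded from the energy space to $L^2$. Let $F\in\A^{\sigma_0-}$ have compact support. The standard existence theorem and Picard iteration give a forward solution of $\tP v=F$. Commuting the energy estimate with $\p_y$ shows that all $\p_y^\alpha v$ have finite energy.

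Put $F'=F-h_x^{ab}\p_a\p_bv-Bv$. The divergence theorem in $z$ gives
\begin{equation}\label{ode}
\td v=x^{-\sigma}\int_0^xs^\sigma F'(s,y)\,ds .
\end{equation}
The bounds that follow hold with all $y$-derivatives. Since $F'\in L^2$, we get $\td v=O(x^{1/2})$, hence $v=O(1)$ and $F'=O(x^{0-})$. If $F'=O(x^{s-})$ with $s\geq0$, then \eqref{ode} gives $\td v=O(x^{s+1-})$. It follows that $v$, $x\p_xv$ and $F'$ are $O(x^{\min(\sigma_0,s+2)-})$. After finitely many steps, $v=O(x^{\sigma_0-})$ and $\td v=O(x^{\sigma_0+1-})$. The equations $x\p_xv=\sigma v+x\td v$ and $x\p_x\td v=-\sigma\td v+xF'$ give the same bounds for all derivatives by $x\p_x$.

\textbf{Step 3: global existence.} Smooth cutoffs whose $x$-derivative vanishes on $\scri$, including functions of $t$, preserve $\D(\mathsf P)$. By a locally finite partition of unity we may assume that $F$ has compact support. The set $J^+(\supp F)\cap\{t\leq T\}$ is compact. On it, Step 2 and the interior theory solve the equation for a time step of uniform length, and the solution has causal support by Step 1. We cut this solution off in $t$ and repeat with the error. Finitely many steps reach any $T$, and the solutions for different $T$ agree by Step 1. Continuity follows from the open mapping theorem.
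\end{proof}

A family of sections depending on a large parameter $\la$ is \emph{tempered} if each of its seminorms is $O(\la^C)$ for some $C$. It is \emph{negligible} on an open subset of $\bM$ if its seminorms over compact subsets of that set are $O(\la^{-\infty})$. The seminorms are those of the weighted space in question. Cutting off near $J^-(Z)\cap\{t\geq t_0\}$, for compact $Z\subset I^-(p)$, we obtain from Proposition \ref{inverse}:
\begin{enumerate}
\item[(N)] If $F_\la$ is supported in $\{t\geq t_0\}$ and is negligible on $I^-(p)$, then so is $P^{-1}F_\la$.
\end{enumerate}

\subsection{The full equations}
The slowly decaying terms in \eqref{dom} are pure gauge, since
\begin{equation}\label{puregauge}
D(x^{n-1}a\,dx+x^n\beta)=x^{n-2}a\,\mathsf e+x^{n-1}dx\cdot(da+n\beta)\mod\A^n .
\end{equation}
They can be removed by a differential operator. With $\top$ denoting the tangential part, let
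\[
Rk=\rho\Big(\frac{x\,k_{NN}}{n-2}\,dx+\frac{2x}nk_N^\top-\frac{x^2}{n(n-2)}d_yk_{NN}\Big).
\]
Then $R$ maps $\D(P)$ to $\D(P')$, and $1-DR$ maps $\D(P)$ to $\A^{n-}$. Consequently
\[
Q=-2(1-DR)P^{-1}:\A_+^{n-2-}\to\A_+^{n-}
\]
has the same support and continuity properties as $P^{-1}$, including (N).

\begin{prop}\label{lin}
If $F\in\A_+^{n-2-}$ and $GF=0$, then $LQF=F$. If $k\in\A_+^{n-}$ and $Lk=0$, then $k=D\xi$ with $\xi\in\A_+^{n+1-}$.
\end{prop}
\begin{proof}
Let $u=-2P^{-1}F$. Then $Gu=G(1-DR)u+\frac12P'Ru\in\A_+^{n-1-}$, and $P'Gu=0$ by \eqref{red}. Hence $Gu=0$ and $LQF=Lu=F$.

For the second claim let $\xi=2(P')^{-1}Gk$. Then $k-D\xi\in\D(P)_+$ is annihilated by $G$ and $L$, and so by $P$. Thus $k=D\xi$. As $k\in\A^{n-}$, formula \eqref{puregauge} shows that the leading coefficients $a,\beta$ of $\xi$ vanish.
\end{proof}

\begin{prop}\label{resp}
Causal perturbations exist. The limit \eqref{data} exists, is independent of the perturbation, and is trilinear in $f_1,f_2,f_3$.
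\end{prop}
\begin{proof}
Differentiating the property of \eqref{fg} in $h$ and using (A1) gives $LKf\in\A^{n-2-}$. For any large $\la$, set
\begin{equation}\label{hier}
\begin{gathered}
\tilde k_j=\chi(\la x)Kf_j,\quad k_j=\tilde k_j-QL\tilde k_j,\quad k_{ij}=-QL_2(k_i,k_j),\quad k_{123}=-QF,\\
F=L_3(k_1,k_2,k_3)+L_2(k_1,k_{23})+L_2(k_2,k_{13})+L_2(k_3,k_{12}).
\end{gathered}
\end{equation}
All factors lie in $\A^0$. Since the supports of the $f_j$ are disjoint, near each point of $\scri$ every product has a factor in $\A^{n-}$. So the sources lie in $\A_+^{n-2-}$. Each is annihilated by $G$, by the Bianchi identity and the equations of lower order. Proposition \ref{lin} shows that \eqref{hier} is a causal perturbation.

Now take any causal perturbation, put $k=k_{123}$, and work near a point of $\scri$ outside the supports. There $Lk\in\A^{2n-2-}$. Since $Gk\in\A^{n-1-}$, and the singular term of $D$ is pure trace, $(DGk)^\circ\in\A^{n-1-}$. Lemma \ref{form} gives $(\p_x^2-\frac{n-1}x\p_x)k^\circ\in\A^{n-1-}$. As $k^\circ\in\A^{n-}$, integration yields
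\begin{equation}\label{lead}
k^\circ=x^n\La\mod\A^{n+1-},\qquad\text{with $\La$ smooth}.
\end{equation}

Suppose two perturbations have the same coefficients for all proper subsets of $I$. By Proposition \ref{lin}, their coefficients $k_I$ differ by $D\xi$ with $\xi\in\A_+^{n+1-}$. Replace the first one by $g_\eps+\frac12\eps^I\mathcal L_{\xi^\sharp}g_\eps$. This preserves the equations and \eqref{bc}, removes the difference, and affects only the coefficients indexed by sets containing $I$. Outside the supports it changes $k_{123}^\circ$ by an element of $\A^{n+1-}$. Induction on $|I|$ proves independence. Trilinearity follows from \eqref{hier}.
\end{proof}

We may therefore use complex data, and we may choose $\rho$ and $\la$ freely in \eqref{hier}. Let $f_0$ be a fourth trace-free tensor, with compact support disjoint from the others. Let $k_0$ be the solution of $Lk_0=0$ constructed from $f_0$ as in \eqref{hier}, but with the time orientation reversed.

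\begin{lemma}\label{green}
With $F$ as in \eqref{hier},
\[
\mathcal I(f_0,f_1,f_2,f_3):=\frac n2\int_\scri\langle f_0,\La(f_1,f_2,f_3)\rangle\,dv_h=-\int_M\langle\widehat k_0,F\rangle\,x^{1-n}dv_{\bg}.
\]
\end{lemma}
\begin{proof}
The operator $L$ is formally symmetric for the pairing $(k,k')=\int\langle\widehat k,k'\rangle x^{1-n}dv_{\bg}$, because it is the second variation of the Einstein--Hilbert action at a solution. Integration by parts gives $(D\xi,k)=-\int\langle\xi,Gk\rangle x^{1-n}dv_{\bg}$ for compactly supported fields. So $DG$ and $P$ are symmetric, and hence so is the zeroth order part $U$ of $P$.

Put $k=k_{123}$. The supports of $k$ and $k_0$ have compact intersection. Over $\{x>\delta\}$, the difference $(k_0,Lk)-(k,Lk_0)$ equals
\[
\int_{x=\delta}\Big(\tfrac12\langle\widehat k_0,\nabla_Nk\rangle-\tfrac12\langle\widehat k,\nabla_Nk_0\rangle-\widehat k_0(N,(Gk)^\sharp)+\widehat k(N,(Gk_0)^\sharp)\Big)x^{1-n}dv_{h_x}.
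\]
Here $k\in\A^{n-}$ and $k_0=f_0$ modulo $\A^2$, where $f_0$, extended by parallel transport, is tangential and trace-free. Only $\frac12\langle f_0,\nabla_Nk\rangle x^{1-n}$ survives as $\delta\to0$, and \eqref{lead} gives the claim. The integral over $M$ converges absolutely, since $F\in\A^{2n-2-}$ near $\supp f_0$ and $k_0\in\A^{n-}$ elsewhere.
\end{proof}

%==================================%
\section{Gravitational waves generated at infinity}\label{secwave}
A \emph{wave packet} at $p\in\scri$ is a family $f=e^{i\la\varphi}b$. Here $\varphi$ is real, with time-like gradient near $p$, and $b$ is a trace-free symmetric tensor supported near $p$ with $b(\nabla\varphi,\cdot)=0$. Write $\nabla\varphi=\kappa\eta$, where $\eta$ is a future unit vector field and $\kappa\neq0$ has either sign. We say that $f$ is \emph{directed along} $(p,\eta(p))$. These notions involve only the boundary metric and its time orientation.

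Let $\T$ be the union of the rays $\gamma_{(y,\eta(y))}$ with $y\in\supp b$. The flow-out of the null covectors $d\varphi+\kappa\,dx$ along the rays is a Lagrangian submanifold of $T^*M$. We denote by $\mathscr L$ the part issuing from $\supp b$.

\subsection{The boundary layer}
For small $x_0$ and $x\leq2x_0$, the initial segments of the rays give a solution $\phi$ of $|d\phi|^2=0$ with $\phi=\varphi$ and $\p_x\phi=\kappa$ on $\scri$. They also give coordinates $(x,w)$, where $w\in\scri$ is the initial point of the ray. With $x$ as parameter, Hamilton's equations are smooth in the other variables and conormal in $x$. Hence
\begin{equation}\label{eik}
y-w\in\A^1,\qquad\phi-\varphi(y)-\kappa(y)x\in\A^2 .
\end{equation}
Let $\Phi$ be the fundamental matrix of $2\nabla_{\nabla\phi}+\Box\phi$ with $\Phi=1$ on $\scri$. It is a positive multiple of parallel transport along the rays, and $\Phi-1\in\A^1$.

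Geometric optics breaks down where $r=\la x$ is bounded. There $\tP=x^{-\nu}Px^\nu$ is modelled on
\[
\mathcal B=\p_r^2+\kappa^2-\sigma(\sigma-1)r^{-2}.
\]
For each eigenvalue of $\sigma$, the kernel of $\mathcal B$ is spanned by the real Bessel solution $\mathsf j=r^\sigma(1+O(r^2))$ and the Hankel solution $H=e^{i\kappa r}\widetilde H$. Here $\widetilde H=1+O(r^{-1})$ is a classical symbol on $r\geq1$. As $H$ and $\overline H$ are independent, $H$ has no zeros and $\mathsf W=\mathsf jH'-\mathsf j'H\neq0$. At $r=0$ we have $\td\,\mathsf j=O(r^{\sigma+1})$ and $\td H=O(r^{-\sigma})$. Also $H=O(r^{1-\sigma-})$ if $\sigma\geq\frac12$, and $H=O(1)$ if $\sigma=0$.

For $\beta(r,y)\in\A^{\sigma_0-}$ supported in $r\leq2$, put
\begin{equation}\label{alpha}
\alpha=\mathsf W^{-1}\Big(H\int_0^r\mathsf j\beta+\mathsf j\int_r^\infty H\beta\Big).
\end{equation}
Then $\mathcal B\alpha=\beta$, and $\alpha=Hc(y)$ for $r\geq2$. Since $\sigma_0\leq\sigma\leq\sigma_0+2$, the bounds above give $\alpha\in\A^{\sigma_0-}$ and $\td\alpha\in\A^{\sigma_0+1-}$, which is the boundary condition.

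We say that a quantity has \emph{order} $l$ if it is $O(\la^{l+\delta})$ for every $\delta>0$. We use two kinds of sources, both supported in $y$ or $w$ within $O(\la^{-1})$ of $\supp b$.
\begin{itemize}
\item An \emph{inner source} of order $l$ is $\la^2e^{i\la\varphi}\beta(\la x,y;\la)$, where the profile $\beta$ is supported in $r\leq2$ and its $\A^{\sigma_0-}$ seminorms in $(r,y)$ have order $l$.
\item An \emph{outer source} of order $l$ is $\la x^{-1}e^{i\la\phi}\beta(x,w;\la)$, where $\beta$ is supported in $r\geq1$ and all $(x\p_x)^j\p_w^\alpha\beta$ have order $l$, uniformly in $x$.
\end{itemize}

\begin{lemma}\label{layer}
Let $F$ be an inner source whose profile is $\beta_0(r,y)$ modulo order $-1$, and let $c_0$ be the coefficient $c$ obtained from $\beta_0$ by \eqref{alpha}. On $\{x<x_0\}$ there is a tempered family $v\in x^{-\nu}\D(P)$, negligible off the initial segments of the rays in $\T$, such that $\tP v-F$ is negligible. Locally in $0<x<x_0$,
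\[
v=e^{i\la\phi}\Phi\big(c_0(w)+O_{C^\infty}(\la^{-1/2})\big).
\]
\end{lemma}
\begin{proof}
By \eqref{twist}, for $r\leq2$,
\begin{equation}\label{in}
\tP\big(e^{i\la\varphi}\alpha(\la x,y)\big)=\la^2e^{i\la\varphi}(\mathcal B\alpha+\la^{-1}B_1\alpha),
\end{equation}
where $B_1$ is a b-operator in $(r,y)$, bounded uniformly in $\la$. Next, $e^{-i\la\phi}\tP e^{i\la\phi}=\tP+i\la(2\nabla_{\nabla\phi}+\Box\phi)$. In the coordinates $(x,w)$ we have $\nabla\phi=(N\phi)\p_x$, and $N\phi-\kappa(w)\in\A^1$. Using \eqref{eik} and $\Phi-1\in\A^1$, we get
\begin{equation}\label{out}
\tP(e^{i\la\phi}\Phi a)=\frac{N\phi}{\kappa}e^{i\la\phi}\Phi\big(\la^2e^{-i\kappa r}\mathcal B(e^{i\kappa r}a)+x^{-1}B_2a\big),
\end{equation}
where $\kappa=\kappa(w)$ and $B_2$ is a b-operator independent of $\la$.

\emph{Inner step.} Given an inner source of order $l$, take $\alpha$ from \eqref{alpha} and set
\[
v=\chi(r)e^{i\la\varphi}\alpha(r,y)+(1-\chi(r))e^{i\la\phi}\Phi\,e^{-i\kappa(w)r}\alpha(r,w).
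\]
On $1\leq r\leq2$, the two expressions being glued have profiles that agree modulo order $l-1$, by \eqref{eik}. By \eqref{in} and \eqref{out}, $\tP v$ equals the given source modulo inner and outer sources of order $l-1$.

\emph{Outer step.} Given an outer source of order $l$, let $\beta'$ be $\kappa(N\phi)^{-1}\Phi^{-1}\beta$, cut off in $x_0\leq x\leq2x_0$. On $r\geq1$, define $a=\widetilde Hc$ by $c(1)=0$ and
\[
\p_rc(r)=-\widetilde H(r)^{-2}\int_0^\infty e^{2i\kappa s}\big(r^{-1}\widetilde H\beta'\big)(r+s)\,ds .
\]
Then $e^{-i\kappa r}\mathcal B(e^{i\kappa r}a)=r^{-1}\beta'$. Integration by parts in $s$ shows that $r\p_rc$ has order $l$, with all derivatives by $r\p_r$ and $\p_w$. Since $r\leq2\la x_0$, integrating in $r$ costs only a factor $\log\la$, so $a$ has order $l$. By \eqref{out}, $(1-\chi(r))e^{i\la\phi}\Phi a$ removes the given source in $x<x_0$. It leaves an inner source of order $l$ and an outer source of order $l-1$.

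An outer step followed by an inner step thus lowers the order by one. We start with an inner step and iterate. Each seminorm of the $j$-th correction and of the $j$-th error is $O(\la^{C-j})$, with $C$ depending only on the seminorm. An asymptotic sum has the stated properties.
\end{proof}

\subsection{Distorted plane waves}
For a wave packet $f$, let $\tilde k=\chi(\la x)Kf$ and $k=\tilde k-QL\tilde k$, as in \eqref{hier}. The family $k$ is tempered in $\A^0$, and in $\A^{n-}$ away from $\supp b$. Wave front sets below are semiclassical, with small parameter $1/\la$, see \cite{Zw}.

\begin{prop}\label{wave}
Suppose that no ray in $\T$ returns in $J^-(p')$. Then the following hold on $I^-(p')$.
\begin{enumerate}
\item The family $k$ is negligible outside $\T$. Over $M$, its wave front set lies in $\mathscr L$ and has no points at fibre infinity.
\item Near a point outside $\supp\rho$ over which $\mathscr L$ has a single sheet, given by the graph of $d\phi$,
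\[
k=\la^\nu e^{i\la\phi}\big(a+O_{C^\infty}(\la^{-1/2})\big),
\]
where $a$ is a nowhere vanishing scalar times the parallel transport of $b$ along the rays.
\end{enumerate}
\end{prop}
\begin{proof}
We first identify the source $L\tilde k$. In coordinates, $x^2LK=\sum_\alpha C_\alpha(x,y)(x\p_y)^\alpha$ with $C_\alpha-C_\alpha^0(y)\in\A^1$. Here the $C^0_\alpha(y)$ are the coefficients for the constant boundary metric $h(y)$. Since $LK$ takes values in $\A^{n-2-}$, we have $x^{|\alpha|}C_\alpha\in\A^{n-}$. So the terms with $|\alpha|<n$ have $C_\alpha^0=0$, and they contribute inner sources of order $-1$ to $r^{-\nu}L\tilde k$. The terms with $|\alpha|\geq n$, and those where $\chi$ is differentiated, contribute inner sources of order $0$. Their profiles modulo order $-1$ are found by taking $h$, $d\varphi$ and $b$ constant.

In that constant model $Kf=\pi(r)f$, with $\pi$ a scalar polynomial and $\pi(0)=1$. This is Schur's lemma, applied to the action of $O(n-1)$ on the trace-free tensors on $\eta^\perp$. Moreover $G\tilde k=0$ in the model, so $L\tilde k=-\frac12P\tilde k$. Thus $-2r^{-\nu}L\tilde k$ has leading profile $\beta_0=\mathcal B(r^{-\nu}\chi\pi)\,b$, with $\sigma=\nu+1$.

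Let $\alpha b$ be the corresponding solution \eqref{alpha}. The function $r^{-\nu}\chi\pi-\alpha$ lies in the kernel of $\mathcal B$ and is a multiple of $H$ for $r\geq2$. It is not zero, because $\pi(0)=1$, $\nu\geq1$ and $\alpha\in\A^{0-}$. Hence $c_0$ in Lemma \ref{layer} is a nowhere vanishing multiple of $b$.

We continue the solution of Lemma \ref{layer} into $M$ by the standard construction of asymptotic solutions through caustics \cite{Du, MF}. For an operator equal to $\Box$ plus a zeroth order term, it extends an asymptotic solution $e^{i\la\phi}a$ along compact segments of rays, as a Lagrangian oscillatory function on the flow-out. The principal symbol is carried by parallel transport, up to a non-zero scalar factor. All our rays leave $J^-(p')$ before returning to $\scri$, so we may cut off outside $J^-(p')$. By (N), the result differs from $\tP^{-1}(-2r^{-\nu}L\tilde k)$ by a family negligible on $I^-(p')$. Finally, $DR$ is a differential operator that vanishes outside $\supp\rho$.
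\end{proof}

For a null covector $\xi$, a \emph{polarization} is a symmetric tensor $A$ with $\widehat A(\xi^\sharp,\cdot)=0$, taken modulo the tensors $\xi\cdot\zeta$.

\begin{lemma}\label{choose}
Let $\xi\in T_q^*M$ be null, and suppose that the ray tangent to $\xi^\sharp$ is $\gamma_\theta$. Let $A$ be a polarization. There is a wave packet directed along $\theta$ such that, after any sufficiently small localization of $b$, the set $\mathscr L$ has a single sheet near $q$, given by the graph of $d\phi$, and
\[
d\phi(q)=\xi,\qquad \nabla^2\phi(q)\geq0\ \text{ with kernel }\R\xi^\sharp,\qquad a(q)=A\ \text{ as polarizations}.
\]
\end{lemma}
\begin{proof}
Let $\theta=(p,\eta)$. The covector $\xi$ fixes $d\varphi(p)$. The geodesic flow identifies the Lagrangian subspaces of $T(T^*\scri)$ at $d\varphi(p)$ with those Lagrangian subspaces of $T_\xi(T^*M)$ that contain the Hamilton field. Among the latter, the graphs of non-negative forms with kernel $\R\xi^\sharp$ form a non-empty open set. Among the former, graphs over $T_p\scri$ are dense. So $\nabla^2\varphi(p)$ can be chosen as required. Since $t$ increases along rays, there is only one sheet near $q$ when $\supp b$ is small.

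Parallel transport takes $\eta^\perp\subset T_p\scri$ to a space-like $(n-1)$-plane at $q$, orthogonal to $\xi^\sharp$ and to a second null vector $\xi'$. Adding some $\xi\cdot\zeta$ to $A$, we arrange that $A(\xi',\cdot)=0$. Then $\widehat A(\xi^\sharp,\xi')=0$ gives $\tr A=0$, and so $A(\xi^\sharp,\cdot)=0$. Thus $A$ is a trace-free tensor on this plane, and it comes from an allowed $b(p)$.
\end{proof}

The results of this section also hold with time reversed, and so apply to $k_0$.

%==================================%
\section{Interactions of distorted plane waves}\label{secint}
Let $f_j=e^{i\la\varphi_j}b_j$, $j=0,1,2,3$, be wave packets with disjoint supports, at points $p_j$. Let $\T_j$ be the corresponding sets of rays, where $\T_0$ consists of rays ending in $\supp b_0$. All the families in \eqref{hier} are tempered. We first show that two waves produce no new propagating wave.

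\begin{lemma}\label{two}
Let $1\leq i<j\leq3$, and suppose that no ray in $\T_i$ or $\T_j$ returns in $J^-(p')$. Then $k_{ij}$ is negligible on $I^-(p')\setminus(\T_i\cap\T_j)$. Near a point of $I^-(p')\cap\T_i\cap\T_j$ where $k_i$ and $k_j$ are as in Proposition \ref{wave}(2),
\[
k_{ij}=\la^{2\nu}e^{i\la(\phi_i+\phi_j)}\big(a_{ij}+O_{C^\infty}(\la^{-1/2})\big).
\]
\end{lemma}
\begin{proof}
The set $\T_i\cap\T_j\cap J^-(p')$ is compact and lies in $M$. On $I^-(p')$, the source $L_2(k_i,k_j)$ is negligible outside this set. Its wave front set consists of sums $\xi+\xi'$ with $\xi\in\mathscr L_i$ and $\xi'\in\mathscr L_j$. These two null covectors belong to distinct rays, so they are not parallel and $|\xi+\xi'|^2\neq0$. Thus $P$ is semiclassically elliptic there.

Cut the source off as in the proof of (N). An elliptic parametrix gives a solution modulo negligible terms, with compact support in $M$ and with wave front set inside that of the source. It has the stated form wherever $k_i$ and $k_j$ are as in Proposition \ref{wave}(2). Now apply (N).
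\end{proof}

The next two propositions give the geometric test.

\begin{prop}\label{no}
Let $p_0,\dots,p_3$ be distinct, and let $f_1,f_3$ be directed along $\theta_1,\theta_3$. Suppose that for $\theta=\theta_1$ and $\theta=\theta_3$,
\begin{equation}\label{miss}
\gamma_\theta\text{ does not return in }J^-(p_0),\qquad\gamma_\theta\cap J^+(p_2)\cap J^-(p_0)=\emptyset .
\end{equation}
If the supports of the $b_j$ are small enough, then $\mathcal I(f_0,f_1,f_2,f_3)=O(\la^{-\infty})$.
\end{prop}
\begin{proof}
Only a compact segment of $\gamma_\theta$ matters in \eqref{miss}, and $\leq$ is closed. So \eqref{miss} is an open condition on $(\theta,p_2,p_0)$. Choose $p_2'\ll p_2$ and $p_0'\gg p_0$, and shrink the supports, so that \eqref{miss} holds with $p_2',p_0'$ for all rays in $\T_1$ and $\T_3$. We also arrange that $\supp b_2\subset I^+(p_2')$ and $\supp b_0\subset I^-(p_0')$.

We work on $I^-(p_0')$. For large $\la$, the wave $k_2$ is supported in $J^+(p_2')$. Near that set, $k_1$, $k_3$ and $k_{13}$ are negligible by Proposition \ref{wave} and Lemma \ref{two}. Hence $L_2(k_1,k_2)$ and $L_2(k_2,k_3)$ are negligible, and by (N) so are $k_{12}$ and $k_{23}$. Every term of $F$ in \eqref{hier} is therefore negligible, in $\A^{n-2-}$ everywhere and in $\A^{2n-2-}$ near $\supp b_0$. Lemma \ref{green} finishes the proof.
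\end{proof}

\begin{prop}\label{yes}
Let $\xi_0,\dots,\xi_3\in T_q^*M$ be pairwise non-parallel null covectors with sum zero, and let $\gamma_j$ be the ray tangent to $\xi_j^\sharp$. Assume the following.
\begin{enumerate}
\item For $j=1,2,3$ we have $\gamma_j=\gamma_{\theta_j}$, with distinct initial points $p_j$. The ray $\gamma_0$ has a final point $p_0$.
\item $p_2\not\ll q$ and $q\not\ll p_0$.
\item None of $\gamma_1,\gamma_2,\gamma_3$ ends at $p_0$, and $\gamma_0$ does not start at $p_2$.
\end{enumerate}
Then there are wave packets $f_j$ at $p_j$, directed along $\theta_j$ for $j\geq1$, such that after any sufficiently small localization of the $b_j$,
\[
\lim_{\la\to\infty}\la^{-(3n-1)/2}\,|\mathcal I(f_0,f_1,f_2,f_3)|>0 .
\]
\end{prop}
\begin{proof}
If one of $\gamma_1,\gamma_2,\gamma_3$ returned in $J^-(p_0)$, then (3) and (C) would give $q\ll p_0$. Likewise $\gamma_0$ has no initial point in $J^+(p_2)$. Moreover $\gamma_0\cap\gamma_2=\{q\}$, since a second common point would give a broken causal curve from $p_2$ to $q$ or from $q$ to $p_0$.

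Take $\rho=0$ near $q$. Choose the packets by Lemma \ref{choose}, with the polarizations of Lemma \ref{amp}. The phase $\phi_0+\dots+\phi_3$ is critical at $q$. Its Hessian there is positive definite, so $q$ is its only critical point in some neighborhood $\mathcal O$.

Choose $p_2'\ll p_2$ and $p_0'\gg p_0$ close to $p_2$ and $p_0$, and shrink the supports. Each term of $F$ is supported in $J^+(\supp\tilde k_2)$. So for large $\la$ the integrand in Lemma \ref{green} is supported in a fixed compact subset of $I^+(p_2')\cap I^-(p_0')$. There Proposition \ref{wave} applies to all four waves, and Lemma \ref{two} applies to the $k_{ij}$. Hence the integrand is negligible outside $\T_0\cap\T_2$. For small supports, the relevant part of this intersection is a compact subset of $\mathcal O$.

In $\mathcal O$ the highest power of $\la$ comes from the terms of $L_2$ and $L_3$ with two derivatives on their arguments. By \eqref{conf}, at $q$ these are the corresponding terms of the Ricci tensor at the constant metric $\bg(q)$. The equations for $k_j$ and $k_{ij}$ show in the same way that $A_j=a_j(q)$ and $A_{ij}=a_{ij}(q)$ satisfy \eqref{lower}. Therefore
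\[
\langle\widehat k_0,F\rangle=\la^{4\nu+2}e^{i\la(\phi_0+\dots+\phi_3)}\big(\mathsf a+O_{C^\infty}(\la^{-1/2})\big),\qquad \mathsf a(q)=\mathcal M,
\]
with $\mathcal M$ as in Appendix \ref{secapp}. By Lemma \ref{amp}, $\mathcal M\neq0$. Stationary phase in $n+1$ variables gives the result.
\end{proof}

Note that $\gamma_1$ and $\gamma_3$ may have cut points and conjugate points before $q$.

%==================================%
\section{Determination of the space-time}\label{secinv}
We begin in one space-time. For $q\in M$, the past and future \emph{cuts} are
\[
C^-(q)=\{p\in V:p\leq q,\ p\not\ll q\},\qquad C^+(q)=\{p\in V:q\leq p,\ q\not\ll p\}.
\]
They are the analogues of the earliest light observation sets of \cite{KLU}. By (C), each of their points is joined to $q$ by a ray. If a future time-like curve in $V$ passes through a point of $C^-(q)$, then it lies in $I^-(q)$ before that point and outside $J^-(q)$ after it. Both conditions are open. So in a flow box of time-like curves, $C^-(q)$ is locally the graph of a continuous function, which depends continuously on $q$. The same is true of $C^+(q)$. Versions of the next lemma appear in \cite{KLU, EH}.

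\begin{lemma}\label{cut}
If $C^-(q)\cap U=C^-(q')\cap U\neq\emptyset$ for an open set $U\subset V$, then $q=q'$.
\end{lemma}
\begin{proof}
Touch the common graph from the future side by a paraboloid. This gives a point $p$ of the cut and a smooth hypersurface $\Sigma\subset U$ through $p$ which avoids $I^-(q)\cup I^-(q')$. Let $\gamma_{(p,\eta)}$ be a ray from $p$ to $q$, and let $q''$ be a point of it just after $p$. The past light cone of $q''$ has normal $\eta+\p_x$ at $p$, and its interior lies in $I^-(q)$. Hence $\eta$ is normal to $\Sigma$. The same holds for $q'$, so both points lie on one ray from $p$.

Suppose that $q$ comes strictly before $q'$. Take a second point $\tilde p$ of the common cut. The path from $\tilde p$ to $q$ to $q'$ is broken at $q$, so $\tilde p\ll q'$, a contradiction.
\end{proof}

Let $\theta=(p_1,\eta)$. We call $(\theta,p_0)$ \emph{admissible} if $p_1\ll_Vp_0$ and $\gamma_\theta$ does not return in $J^-(p_0)$. This is an open condition. For an admissible pair, let $q(\theta,p_0)\in M$ be the last point of $\gamma_\theta$ in $J^-(p_0)$.

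\begin{lemma}\label{adm}
\begin{enumerate}
\item The point $q(\theta,p_0)$ is the only $q\in\gamma_\theta$ with $p_0\in C^+(q)$. It depends continuously on $(\theta,p_0)$.
\item The points $q(\theta,p_0)$ make up $W(V)$.
\item Let $q=q(\theta,p_0)$. A null direction at a point $q'$, close to the direction of $\gamma_\theta$ at $q$, is tangent to a ray $\gamma_{\theta'}$, and $q'=q(\theta',p_0')$ for an admissible pair close to $(\theta,p_0)$. Here $\theta'$ depends smoothly, and $p_0'$ continuously, on the point and the direction.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The points after $q(\theta,p_0)$ lie outside $J^-(p_0)$. The points before it lie in $I^-(p_0)$, since otherwise (C) would force $\gamma_\theta$ to end at $p_0$. Both conditions are open.

(2) Since $V$ is open, $q(\theta,p_0)\in W(V)$. Conversely, let $p\ll q\ll p'$ with $p\ll_Vp'$. A time-like curve in $V$ from $p$ to $p'$ meets $C^-(q)$ at a point $p_1$, and later meets $C^+(q)$ at a point $p_0$. Let $\gamma_\theta$ join $p_1$ to $q$. Move $p_0$ slightly within $C^+(q)$ so that $\gamma_\theta$ does not end at $p_0$. Then $(\theta,p_0)$ is admissible by (C), and $q=q(\theta,p_0)$.

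(3) The direction determines $\theta'$ smoothly because $\gamma_\theta$ is transversal to $\scri$. Let $p_0'$ be the point where a fixed time-like curve through $p_0$ meets $C^+(q')$, and use (1).
\end{proof}

Now assume the hypotheses of Theorem \ref{main}. If $(\theta,p_0)$ is admissible in both space-times, we say that the points $q^{(1)}(\theta,p_0)$ and $q^{(2)}(\theta,p_0)$ are \emph{matched}. The data are used only in the following proposition.

\begin{prop}\label{key}
If $q^{(1)}$ and $q^{(2)}$ are matched, then $C^-(q^{(1)})\subset J^-(q^{(2)})$ and $C^-(q^{(2)})\subset J^-(q^{(1)})$.
\end{prop}
\begin{proof}
Let the points be matched by $(\theta_1,p_0)$, with $\theta_1$ based at $p_1$. Write $q=q^{(1)}$ and $\gamma_1=\gamma^{(1)}_{\theta_1}$. Suppose that
\begin{equation}\label{contra}
p_2\in C^-(q),\qquad p_2\notin J^-\big(q^{(2)}(\theta_1,p_0)\big).
\end{equation}
The second condition is open in $(p_2,p_0)$. We make two small adjustments.

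First move $p_0$ along a time-like curve. Then $q$ moves continuously and strictly monotonically along $\gamma_1$, and we let $p_2$ follow the cut $C^-(q)$. Conjugate points along a null geodesic are isolated \cite[Chap.\ 10]{BEE}. So we may assume that $q$ is not conjugate to $p_1$ along $\gamma_1$.

Next fix $q$. Take three candidates for $p_0$ in $C^+(q)$ and three for $p_2$ in $C^-(q)\setminus\{p_1\}$, all close to the present points. Join each of them to $q$ by a ray, called $\gamma_0$ or $\gamma_2$. In at most three of the nine pairs does $\gamma_0$ start at $p_2$, and in at most three does $\gamma_2$ end at $p_0$. We keep a pair for which neither happens. Then \eqref{contra} still holds, and $\gamma_0,\gamma_1,\gamma_2$ are distinct.

The directions of these three rays at $q$ span a Lorentzian $3$-plane, whose null directions form a circle. Let $\gamma_3$ be the ray through $q$ in a direction on this circle that is close to, but different from, that of $\gamma_1$. Any three of the four directions are linearly independent. Hence they are spanned by non-zero vectors $\xi_j^\sharp$ with sum zero. We have $\gamma_3=\gamma_{\theta_3}^{(1)}$ with $\theta_3$ close to $\theta_1$. As $q$ is not conjugate to $p_1$, the map from null directions at $q$ to initial points on $\scri$ is an immersion near the direction of $\gamma_1$. So $p_3\neq p_1$. Since admissibility is open, neither $\gamma_1$ nor $\gamma_3$ ends at $p_0$. Thus Proposition \ref{yes} applies in $M^{(1)}$.

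In $M^{(2)}$, condition \eqref{contra} implies \eqref{miss} for $\theta_1$. By openness, \eqref{miss} also holds for $\theta_3$ if it was chosen close enough to $\theta_1$. Take the packets of Proposition \ref{yes}, with small supports in $V$. Then $\mathcal I^{(1)}$ is unbounded, while $\mathcal I^{(2)}=O(\la^{-\infty})$ by Proposition \ref{no}. But $\mathcal I^{(1)}=\mathcal I^{(2)}$. This contradiction proves the first inclusion, and the second follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: matching is one-to-one.} Suppose that $q\in M^{(1)}$ is matched with both $q'$ and $q''$. Exchanging their names if necessary, assume $q'\not\ll q''$. Let $q$ and $q'$ be matched by $(\theta,p_0)$, with $\theta$ based at $p_1$. Choose a flow box $U\subset V$ of time-like curves that begin at points $\ll_Vp_1$ and end at points $\gg_Vp_0$. Each curve meets $C^-(q)$ and $C^-(q')$. By Proposition \ref{key}, it does so at the same point $p$, and $p\leq q''$. The curve ends in $I^+(q')$, hence outside $J^-(q'')$. So it meets $C^-(q'')$ at a point $p''$ not earlier than $p$. Proposition \ref{key} gives $p''\leq q$, and so $p''=p$. Thus $C^-(q')$ and $C^-(q'')$ agree in $U$, and $q'=q''$ by Lemma \ref{cut}.

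By symmetry, matching defines a bijection $\Psi:O^{(1)}\to O^{(2)}$ between subsets $O^{(i)}\subset W^{(i)}(V)$.

\textbf{Step 2: $\Psi$ is a conformal diffeomorphism.} By Lemma \ref{adm}(1) and (3), the sets $O^{(i)}$ are open and $\Psi$ is a homeomorphism. In the notation of part (3), $\Psi(q')\in\gamma^{(2)}_{\theta'}$. Near $q$, choose two distinct smooth fields of null directions close to the direction of $\gamma_\theta$. They give smooth maps $q'\mapsto\theta',\theta''$, and $\Psi(q')$ is a point of intersection of $\gamma^{(2)}_{\theta'}$ and $\gamma^{(2)}_{\theta''}$. These rays are distinct, hence not tangent. The equation $\gamma^{(2)}_{\theta'}(s')=\gamma^{(2)}_{\theta''}(s'')$ therefore has injective differential in $(s',s'')$. By the implicit function theorem, applied to two of its components, its continuous solution is smooth in $q'$. So $\Psi$ is smooth, and likewise $\Psi^{-1}$.

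The map $\Psi$ takes $\gamma^{(1)}_{\theta'}$ into $\gamma^{(2)}_{\theta'}$ near $q$. Hence the quadratic form $\Psi^*g^{(2)}$ vanishes on an open part of the light cone of $g^{(1)}$ at $q$. It follows that $\Psi^*g^{(2)}=\omega^{-2}g^{(1)}$, with $\omega$ smooth and positive.

\textbf{Step 3: $\Psi$ is an isometry.} Both metrics are Einstein. By the conformal law used in \eqref{conf}, the $g^{(1)}$-Hessian of $\omega$ is pure trace. So $\omega$ is an affine function of the $g^{(1)}$-affine parameter on null geodesics.

Let $(\theta,p_0)$ be admissible in both space-times, and let $\mu:[0,1]\to V$ be a time-like curve from $p_1$ to $p_0$. The pairs $(\theta,\mu(s))$, $0<s\leq1$, are admissible in both, and $q^{(i)}(\theta,\mu(s))\to p_1$ as $s\to0$. Thus $\Psi$ maps the whole segment of $\gamma_\theta^{(1)}$ between $p_1$ and $q^{(1)}(\theta,p_0)$ onto the corresponding segment of $\gamma_\theta^{(2)}$.

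Affine parameters of $g$ and $\bg$ are related by $d\tau=x^{-2}d\bar\tau$. So a ray has infinite $g$-affine length near an end on $\scri$. On our segment write $\omega=\omega_0+\omega_1\tau$, where $\tau\to+\infty$ towards $p_1$. Positivity gives $\omega_1\geq0$. If $\omega_1>0$, the $g^{(2)}$-affine length $\int\omega^{-2}d\tau$ is finite, which is impossible. Hence $d\omega$ annihilates the direction of $\gamma_\theta$. By Lemma \ref{adm}(3), this holds for an open set of null directions at each point of $O^{(1)}$. So $d\omega=0$. Since both metrics satisfy \eqref{ein}, $\omega=1$.

\textbf{Step 4: the admissible pairs are the same.} Suppose that $(\theta,p_0)$ is admissible in $M^{(1)}$, but that $\gamma_\theta^{(2)}$ ends at a point $p_*\leq p_0$. Moving $p_0$ slightly to the future, we may choose the curve $\mu$ of Step 3 so that it avoids $p_*$. Let $s_*>0$ be the first parameter with $p_*\leq\mu(s_*)$. For $0<s<s_*$, the pair $(\theta,\mu(s))$ is admissible in both space-times.

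Since $p_*\neq\mu(s_*)$, property (C) shows that every point of $\gamma^{(2)}_\theta$ before $p_*$ lies in $I^-(\mu(s_*))$. Hence $q^{(2)}(\theta,\mu(s))\to p_*$ as $s\to s_*$. On the other hand, $q^{(1)}(\theta,\mu(s))$ tends to the interior point $q^{(1)}(\theta,\mu(s_*))$. So the isometry $\Psi$ maps a null segment of finite affine length onto one of infinite affine length. This is a contradiction.

By symmetry the admissible pairs coincide, and Lemma \ref{adm}(2) gives $O^{(i)}=W^{(i)}(V)$.

\textbf{Step 5: boundary values.} Let $p'\ll_Vp\ll_Vp''$. The proof of Lemma \ref{adm}(2) shows that $\Psi$ maps $I^+(p')\cap I^-(p'')\cap M^{(1)}$ into the corresponding set in $M^{(2)}$. These diamonds form a neighborhood basis of $p$ in both $\bM^{(1)}$ and $\bM^{(2)}$. Therefore $\Psi(q)\to p$ as $q\to p$.
\end{proof}

\appendix
%==================================%
\section{Computation of the principal symbol of the interaction term}\label{secapp}
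Let $\mathsf m=\bg(q)$, regarded as a constant metric on $T_qM$. Let $\xi_0,\dots,\xi_3$ be pairwise non-parallel null covectors with sum zero. The numbers $s_{ij}=\langle\xi_i,\xi_j\rangle$, $i\neq j$, are real and non-zero. For non-empty $I\subset\{1,2,3\}$, put $\xi_I=\sum_{j\in I}\xi_j$ and $e_I=\eps^Ie^{i\xi_I}$. We compute modulo the $\eps_j^2$. For constant tensors $A_I$, write
\[
\mathsf g=\mathsf m+\sum_IA_Ie_I,\qquad\Ric(\mathsf g)=\sum_IR_Ie_I .
\]
Then $R_I$ is $\ell(\xi_I)A_I$ plus terms that involve only proper subsets of $I$, where
\[
\ell(\xi)A=\tfrac12|\xi|^2A-\xi\cdot\widehat A(\xi^\sharp,\cdot).
\]
Assume that
\begin{equation}\label{lower}
R_I=0\quad\text{for }|I|\leq2 .
\end{equation}
In particular $A_1,A_2,A_3$ define polarizations. For $A_0$ with $\widehat A_0(\xi_0^\sharp,\cdot)=0$, put $\mathcal M=\langle\widehat A_0,R_{123}\rangle$. This is the tree amplitude for the scattering of gravitons, known in physics since DeWitt \cite{DW}. We derive what we need from the classical reduction of the vacuum equations with one translation symmetry.

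\begin{lemma}\label{amp}
The number $\mathcal M$ depends only on the $\xi_j$ and on the polarizations defined by $A_0,\dots,A_3$. For a suitable choice of polarizations,
\[
\mathcal M=16\,\frac{s_{12}^2s_{13}^2+s_{12}^2s_{23}^2+s_{13}^2s_{23}^2}{s_{12}s_{13}s_{23}}\neq0 .
\]
\end{lemma}
\begin{proof}
Since $\xi_{123}=-\xi_0$ is null, $\ell(\xi_{123})A_{123}$ has the form $\xi_0\cdot\zeta$. So $\mathcal M$ does not depend on $A_{123}$. The Bianchi identity and \eqref{lower} give $\widehat R_{123}(\xi_0^\sharp,\cdot)=0$. So $\mathcal M$ is unchanged when $\xi_0\cdot\zeta$ is added to $A_0$.

Replace $\mathsf g$ by $\mathsf g+\mathcal L_X\mathsf g$, with $X=e_I\zeta^\sharp$. The Ricci tensor changes by $\mathcal L_X\Ric(\mathsf g)$, which vanishes because $e_Ie_{123}=0$. The coefficient $A_I$ changes by $2i\xi_I\cdot\zeta$, and otherwise only coefficients indexed by sets containing $I$ change. For $|I|=2$ the covector $\xi_I$ is not null, so \eqref{lower} determines $A_I$ up to tensors $\xi_I\cdot\zeta$. Induction on $|I|$ proves the first claim.

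The vectors $\xi_j^\sharp$ span a Lorentzian $3$-plane $\Pi$. As $n\geq3$, there is an orthogonal splitting $\mathsf m=\mathsf m_\Pi+dz^2+\mathsf m'$, where $\mathsf m'$ is absent if $n=3$. For a function $\psi$ and a metric $\gamma$ on $\Pi$, the formulas for warped products and conformal changes give
\[
\Ric\big(e^{-2\psi}\gamma+e^{2\psi}dz^2+\mathsf m'\big)=\Ric(\gamma)-2\,d\psi\cdot d\psi+(\Box_\gamma\psi)(\gamma-e^{4\psi}dz^2).
\]
We take $\mathsf g$ to be this metric, with
\[
\psi=e_1+e_2+e_3,\qquad\gamma=\mathsf m_\Pi-\sum_{1\leq i<j\leq3}\frac4{s_{ij}}\,\xi_i\cdot\xi_j\;e_{ij}.
\]
The tensor $A=\xi_i\cdot\xi_j$ satisfies $\widehat A(\xi_{ij}^\sharp,\cdot)=0$. Hence $\ell(\xi_{ij})A=s_{ij}A$, and the linear coordinates are harmonic for $\gamma$. Since all products $e_{ij}e_{kl}$ vanish, we obtain
\[
\Ric(\gamma)=2\,d\psi\cdot d\psi,\qquad\Box_\gamma\psi=-4\mathsf s\,e_{123},\qquad\mathsf s=\frac{s_{13}s_{23}}{s_{12}}+\frac{s_{12}s_{23}}{s_{13}}+\frac{s_{12}s_{13}}{s_{23}}.
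\]
Thus \eqref{lower} holds, with $A_1=A_2=A_3=2(dz^2-\mathsf m_\Pi)$ and $R_{123}=4\mathsf s(dz^2-\mathsf m_\Pi)$. Take $A_0=2(dz^2-\mathsf m_\Pi)$ as well. Then $\widehat A_0=4dz^2+2\mathsf m'$ annihilates $\xi_0^\sharp$, and $\mathcal M=16\,\mathsf s$.
\end{proof}

\end{document}
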